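\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\E}{{\cal E}}

\begin{document}

\begin{titlepage}
\begin{center}
\vspace*{2cm}
{\Large \bf Summation of the Mass Expansion of the Sine-Gordon and Massive Thirring Models at Finite Temperature}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip 1.5in

\begin{abstract}
The mass expansion which identifies the massive Thirring and sine-Gordon models at finite temperature is summed in the thermodynamic limit, for every attractive coupling, every mass and every temperature. The Thirring partition function on a ring is shown to have only imaginary zeros in the mass. The two models have the same pressure and the same correlations of the mass densities, and the derivative of the pressure with respect to the squared mass is a Stieltjes function. The expansion has a finite radius of convergence, for which we give an explicit lower bound. Its Pad\'e approximants yield upper and lower bounds on the pressure that converge geometrically at every mass.
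\end{abstract}
\end{titlepage}

\section{Introduction}

A two-dimensional theory of fermions can often be rewritten as a theory of bosons. The best known instance relates the massive Thirring and sine-Gordon models,
\begin{align}
{\cal L}_T&=-i\bar\psi\gamma_\mu\partial_\mu\psi-\tfrac12 g^2(\bar\psi\gamma_\mu\psi)^2-m(\sigma_++\sigma_-),\\
{\cal L}_{SG}&=\tfrac12\,\partial_\mu\varphi\,\partial_\mu\varphi-2m:\!\cos\lambda\varphi\!:\ .
\end{align}
Here $\sigma_\pm$ are the two chiral halves of the mass term. Coleman \cite{coleman} found that the expansions in $m$ agree when
\begin{equation}
b\equiv\frac{\lambda^2}{4\pi}=\frac1{1+g^2/\pi},\qquad \sigma_\pm=\;:\!e^{\pm i\lambda\varphi}\!:\ . \label{dict}
\end{equation}
We normalize $m$ so that $\langle\sigma_+(x)\sigma_-(0)\rangle\simeq|x|^{-2b}$ at short distances. Throughout, $g^2>0$, that is $0<b<1$.

At zero temperature the comparison has been freed from perturbation theory in several situations. Fr\"ohlich and Seiler \cite{fs} did so in the presence of an additional long-range interaction. Benfatto, Falco and Mastropietro \cite{bfm} treated weak coupling with the mass term confined to a bounded region, and Bauerschmidt and Webb \cite{bw} treated $g=0$ in infinite volume. For $b<1$, the convergence of the series in a bounded region and the existence of the zero-temperature pressure go back to Fr\"ohlich \cite{frohlich}.

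At finite temperature, Del\'epine, Gonz\'alez Felipe and Weyers \cite{dgw} showed with path integrals that the two series still agree term by term. G\'omez Nicola and Steer \cite{gs} added correlation functions and a chemical potential. In infinite volume only the expansion of the pressure is meaningful, and we shall see that it diverges once $m$ is large compared with $T^{2-b}$. A term-by-term identity therefore does not by itself reach low temperatures. The Bethe ansatz supplies an integral equation for the pressure \cite{ddv}, but it starts from a lattice model and not from the series.

Whether the series can be summed depends on the zeros of the partition function in the complex mass plane. For free fermions these are eigenvalues of the Dirac operator, hence imaginary. With interactions, theorems of Lee--Yang type \cite{ly} are known on the lattice, for strongly coupled gauge fields \cite{ss} and for Hubbard-like Hamiltonians \cite{rmzt}. Forrester \cite{forrester} conjectured the analogous property for a two-component logarithmic lattice gas on a line. For the continuum sine-Gordon model the question is raised in the appendix of Ref.~\cite{lsz}. A negative answer for $\frac12<b<1$ is stated in Ref.~\cite{nw}; we explain in Section 3 why that argument does not apply.

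In this paper we locate the zeros and sum the series. Let $\beta=1/T$, and allow an imaginary chemical potential $i\theta T$ with $|\theta|<\pi$. Let $Z_T$ be the Thirring partition function on a ring of length $L$. Let $Z_{SG}$ be the sine-Gordon partition function on the line, with the interaction acting on an interval of length $\ell$. Both are defined in Section 2 and equal $1$ at $m=0$. With $\gamma(x)=\Gamma(x)/\Gamma(1-x)$, put
\begin{equation}
J(b)=\pi(2\pi T)^{2b-2}\,\gamma\Big(\frac b2+\frac{b\theta}{2\pi}\Big)\gamma\Big(\frac b2-\frac{b\theta}{2\pi}\Big)\gamma(1-b),
\qquad m_0=\frac1{J(b/2)} . \label{J}
\end{equation}
We prove the following for all $T>0$ and all $0<b<1$.

\medskip\noindent{\bf (A)} {\em For every $L$,
\begin{equation}
Z_T(m)=\prod_j\big(1+m^2/t_j^2\big),\qquad t_j>0, \label{A}
\end{equation}
and $Z_{SG}$ has a product of the same form for every $\ell$. More generally, neither function vanishes when $\sigma_+$ and $\sigma_-$ are given bounded, position-dependent complex masses with values in a closed sector $|\arg m|\le\alpha<\pi/2$.}

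\medskip\noindent{\bf (B)} {\em There is a positive measure $N$ on $[m_0,\infty)$, with $\int t^{-2}dN=J(b)$, such that
\begin{equation}
\lim_{L\to\infty}\frac{\ln Z_T}{\beta L}=\lim_{\ell\to\infty}\frac{\ln Z_{SG}}{\beta\ell}=p(m)\equiv\int\ln\Big(1+\frac{m^2}{t^2}\Big)dN(t) \label{B}
\end{equation}
locally uniformly for complex $m$ off the rays $\pm i[m_0,\infty)$. For every $m>0$, all smeared correlation functions of $\sigma_\pm$ and of $:\!e^{\pm i\lambda\varphi}\!:$ converge, to the same limits. The radius of convergence of $p=\sum_k c_km^{2k}$ is $m_*=\min\operatorname{supp}N\ge m_0$, a finite multiple of $T^{2-b}$.}

\medskip\noindent{\bf (C)} {\em Let $dp_n/d(m^2)$ be the $[n-1/n]$ Pad\'e approximant of $dp/d(m^2)$, which is determined by $c_1,\dots,c_{2n}$, and let $p_n(0)=0$. For every $m>0$,}
\begin{equation}
0\le p(m)-p_n(m)\le4\,p(m)\left(\frac{\sqrt{m^2+m_0^2}-m_0}{\sqrt{m^2+m_0^2}+m_0}\right)^{2n}. \label{C}
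\end{equation}

\section{The two partition functions at finite temperature}

Write $z=x_1+ix_0$, and let $\sigma_\pm$ have separate bounded masses $m_\pm(z)$. In both models the mass expansion has the form
\begin{equation}
Z=\sum_{n=0}^\infty\frac1{n!^2}\int K(z_1,\dots,z_{2n})\prod_{j=1}^{2n}m_{q_j}(z_j)\,d^2z_j, \label{Z}
\end{equation}
where $n$ of the charges $q_j$ are $+1$ and $n$ are $-1$. We set $D=\sum_jq_jz_j$.

We begin with the Thirring model on the torus $z\sim z+L\sim z+i\beta$, with antiperiodic fermions. Define
\begin{align}
E(z)&=\frac\beta\pi\sinh\frac{\pi z}\beta\,\prod_{k\ge1}
\frac{(1-e^{2\pi(z-kL)/\beta})(1-e^{-2\pi(z+kL)/\beta})}{(1-e^{-2\pi kL/\beta})^2},\\
G(z)&=-\frac1{2\pi}\ln|E(z)|+\frac{(\re z)^2}{2\beta L}.
\end{align}
Then $G$ is doubly periodic, $-\nabla^2G=\delta-1/\beta L$, and $G+\frac1{2\pi}\ln|z|$ vanishes at $z=0$. For $w=(w_0,w_1)$ put
\[
u_w(z)=2\pi\Big(\frac{w_1\re z}L+\frac{w_0\im z}\beta\Big),\qquad
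S_w=\frac1{8\pi}\int|\nabla u_w|^2=\frac\pi2\Big(\frac{w_1^2\beta}L+\frac{w_0^2L}\beta\Big),
\]
\begin{equation}
\Theta_b(z)=\sum_{w\in\mathbb Z^2}(-1)^{w_0w_1}e^{-S_w/b+iu_w(z)} .
\end{equation}
With $a=\theta L/2\pi$, the Thirring kernel is
\begin{equation}
K_L=\frac{\Theta_b(a+D)}{\Theta_b(a)}\exp\Big(-4\pi b\sum_{j<k}q_jq_kG(z_j-z_k)\Big). \label{KL}
\end{equation}
For $b=1$ this is the free fermion correlator, as Eq.(\ref{frob}) below shows. The chiral rotation of Ref.~\cite{dgw} supplies the factor $b$ in the exponential. On a ring the auxiliary vector field also has a constant part \cite{sw,ag}, whose Gaussian average multiplies the term $w$ by $e^{-g^2S_w/\pi}$ and so turns $\Theta_1$ into $\Theta_b$. We take Eqs.(\ref{Z}) and (\ref{KL}) as the definition of the renormalized model. The convergence of the series is proved in Section 3.

Poisson summation over $w_1$ gives $\Theta_b(z)=\sqrt{2bL/\beta}\,e^{-2\pi b(\re z)^2/\beta L}R(z)$, where
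\[
R(z)=\sum_{k\in\mathbb Z}\ \sum_{l\in\mathbb Z+k/2}\exp\Big[-\frac{\pi L}\beta\Big(\frac{k^2}{2b}+2bl^2\Big)+\frac{4\pi bl\re z+2\pi ik\im z}\beta\Big].
\]
Since $\sum_{j<k}q_jq_k(\re z_j-\re z_k)^2=-(\re D)^2$, it follows that
\begin{equation}
K_L=\frac{R(a+D)}{R(a)}\,e^{-2b\theta\re D/\beta}\prod_{j<k}|E(z_j-z_k)|^{2bq_jq_k}. \label{KL2}
\end{equation}
At $b=1$ we have $R=|\vartheta|^2$, with $\vartheta(z)=\sum_ne^{-\pi n^2L/\beta+2\pi nz/\beta}$, so $\Theta_1\ge0$ and $\Theta_1(a)>0$. For $b<1$, $\Theta_b$ is a Gaussian average of translates of $\Theta_1$. It therefore lies between two positive constants.

For the sine-Gordon model on the cylinder $z\sim z+i\beta$ the kernel is \cite{dgw,gs}
\begin{equation}
K_\infty=e^{-2b\theta\re D/\beta}\prod_{j<k}\Big|\frac\beta\pi\sinh\frac{\pi(z_j-z_k)}\beta\Big|^{2bq_jq_k}, \label{Kinf}
\end{equation}
and the masses are taken to have bounded support. The first factor comes from the topological term which represents the chemical potential. For $b<1$ the functional integral is equal to the sum of the series (\ref{Z}) \cite{frohlich,jsw}. Denote by $K^{(2)}(z)$ the kernel of one pair with $D=z$. The substitution $z\to e^{2\pi z/\beta}$ and the complex beta integral give
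\begin{equation}
\int K^{(2)}_\infty\,d^2z=J(b),\qquad \int\big(K_\infty^{(2)}\big)^{1/2}d^2z=J(b/2). \label{ints}
\end{equation}

We need two comparisons between the kernels. As $L\to\infty$, only the term $k=l=0$ of $R(a+z)$ survives, locally uniformly in $z$. Hence for each $n$
\begin{equation}
K_L/K_\infty\to1\quad\hbox{uniformly on bounded sets.} \label{loc}
\end{equation}
For $|\re z|\le L/2$, each term of $R(z)$ is at most $\exp[-\frac{\pi L}\beta(\frac{k^2}{2b}+2b(l^2-|l|))]$ in modulus, and the bracket multiplying $\pi L/\beta$ is never negative. Thus $R$ is bounded there, uniformly in $L\ge\beta$. For large $L$ this gives
\begin{equation}
K^{(2)}_L(z)\le CK^{(2)}_\infty(z)\quad\hbox{on the fundamental domain }|a+\re z|\le L/2. \label{dom}
\end{equation}

\section{The zeros in the complex mass plane}

Let ${\cal H}$ consist of the zero polynomial and of all polynomials that do not vanish when every variable has a positive real part. By the theorems of Hurwitz and Gauss--Lucas, ${\cal H}$ is closed under limits of bounded degree, positive rescalings, identification of variables, differentiation, and setting a variable to zero \cite{cosw}. In particular, the coefficient of any power of a variable is again in ${\cal H}$.

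Fix finitely many distinct points $z_j$ on the torus, with charges $q_j$, and let
\begin{equation}
P_b(t)=\sum_IK_L(I)\,t^I,\qquad t^I=\prod_{j\in I}t_j, \label{P}
\end{equation}
where $I$ runs over the neutral subsets. Our first aim is to show that $P_b\in{\cal H}$ for $0<b\le1$.

The idea is that an attractive coupling acts as a dielectric medium, as in the picture of Kosterlitz and Thouless \cite{kt}. We build this medium out of small conductors. Each conductor is made of free fermion charges, by operations which do not leave ${\cal H}$.

\medskip\noindent{\em Free fermions.} For $b=1$, the Frobenius--Fay determinant formula \cite{fay} turns Eq.(\ref{KL2}) into
\begin{equation}
K_L=\big|\det{\cal S}(z_j-z_k)\big|^2,\qquad {\cal S}(z)=e^{-\theta z/\beta}\frac{\vartheta(a+z)}{\vartheta(a)E(z)}, \label{frob}
\end{equation}
where $j$ labels the positive charges and $k$ the negative ones. Let $t_\pm$ be the diagonal matrices of the corresponding variables. By the Cauchy--Binet formula,
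\[
P_1=\det(1+t_+{\cal S}t_-{\cal S}^\dagger)=\Big(\prod_jt_j\Big)\det\begin{pmatrix}t_+^{-1}&{\cal S}\\-{\cal S}^\dagger&t_-^{-1}\end{pmatrix}.
\]
The last matrix has a positive definite Hermitian part when all $\re t_j>0$. Hence $P_1\in{\cal H}$.

\medskip\noindent{\em Conductors.} For $w\in\mathbb R^2$ and a neutral charge distribution $\nu$ of finite energy, define the quadratic form
\begin{align}
\E_b(w,\nu)&=S_w/b-\langle\nu,u_w\rangle-2\pi b\langle\nu,G\nu\rangle\nonumber\\
&=\min_\phi\Big[\frac1{8\pi b}\int|\nabla\phi|^2-\langle\nu,\phi\rangle\Big]. \label{E}
\end{align}
The minimum is over $\phi$ with $\phi-u_w$ periodic, and a branch of $u_w$ is fixed on each disc that carries charge. Quadratic forms are extended to imaginary $\nu$ by bilinearity.

Let $B_j$ be disjoint closed discs of radius $\eta$ centred at $z_j$. Let $\nu_I$ be obtained by spreading $q_j$ uniformly on $\partial B_j$ for each $j\in I$. The mean value property and neutrality give
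\[
2\pi\langle\nu_I,G\nu_I\rangle=4\pi\sum_{j<k\in I}q_jq_kG(z_j-z_k)-|I|\ln\eta .
\]
With $\chi(w)=(-1)^{w_0w_1}e^{iu_w(a)}$ we therefore have
\begin{equation}
\Theta_b(a)P_b(t)=\sum_I(\eta^{-b}t)^I\sum_{w\in\mathbb Z^2}\chi(w)\,e^{-\E_b(w,i\nu_I)}. \label{PE}
\end{equation}

Let $\Gamma$ be a finite family of pairs of concentric circles. The closed discs bounded by the outer circles must be disjoint from one another and from the $B_j$. Turning the circles into insulated conductors replaces $\E_1$ by the quadratic form
\begin{equation}
\E^\Gamma(w,\nu)=\sup_\mu\E_1(w,\nu+\mu),
\end{equation}
where $\mu$ runs over smooth densities on the circles with zero total charge on each circle. We claim that
\begin{equation}
P^\Gamma(t)\equiv\sum_It^I\sum_{w\in\mathbb Z^2}\chi(w)\,e^{-\E^\Gamma(w,i\nu_I)}\ \in\ {\cal H}. \label{PG}
\end{equation}

To see this, add to $P_1$ equally spaced positive charges on each outer circle and negative charges on each inner one. Identify all the new variables belonging to the same circle, and extract the $n$th power of each. Then let the spacing tend to zero. The result lies in ${\cal H}$. It is the polynomial in which $n$ further charges are integrated over each circle.

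Write the charge on the circles as $n\tau+\mu$, where $\tau$ is uniform with total $\pm1$ on each circle. The part $n\tau$ contributes only a constant factor. Indeed, $G\tau$ is constant on each circle and takes a single value outside the discs, and $\langle\tau,u_w\rangle=0$ because the circles in a pair are concentric.

For two points on the same circle put $\tilde G=G+\frac1{2\pi}\ln|z-z'|$, and put $\tilde G=G$ for points on different circles. The kernel $\tilde G$ is smooth. The logarithms that we have removed give the weight $\prod|z-z'|^2$ of a circular unitary ensemble on each circle. Denote by $\langle\ \rangle_n$ the average over these independent ensembles. Up to a positive constant, the coefficient of $(t/\eta)^I$ is now
\begin{equation}
\sum_w\chi(w)e^{-\E_1(w,i\nu_I)}\Big\langle\exp\Big(i\langle\mu,u_w+4\pi iG\nu_I\rangle-2\pi\langle\mu,\tilde G\mu\rangle\Big)\Big\rangle_n. \label{cue}
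\end{equation}

Describe $\mu$ by the real sequence $X$ of its modes $\sqrt{2/k}\int\cos k\alpha\,d\mu$ and $\sqrt{2/k}\int\sin k\alpha\,d\mu$, where $k\ge1$ and $\alpha$ is the angle on each circle. Write
\[
\langle\mu,u_w+4\pi G\nu\rangle=v(w,\nu)\cdot X,\qquad 2\pi\langle\mu,\tilde G\mu\rangle=\tfrac12X\cdot VX .
\]
The entries of $v$ and $V$ decrease rapidly. For $\mu$ of finite energy, $2\pi\langle\mu,G\mu\rangle=\frac12X\cdot(1+V)X$. This energy is strictly positive for $\mu\ne0$ and $V$ is of trace class, so $1+V\ge c_0$ for some $0<c_0\le1$. Consequently
\begin{equation}
\E^\Gamma=\E_1+\tfrac12\,v\cdot(1+V)^{-1}v. \label{EG}
\end{equation}

We now use the strong Szeg\H o theorem, together with the monotonicity of Toeplitz determinants \cite{simon}. In our variables they state that, for real $y$ with finitely many nonzero entries,
\begin{equation}
\langle e^{y\cdot X}\rangle_n\ \hbox{ increases to }\ e^{|y|^2/2}\quad(n\to\infty). \label{szego}
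\end{equation}
Thus any finite set of modes becomes standard Gaussian, and $\langle X_i^2\rangle_n\le1$. As the entries of $v$ and $V$ are summable, the exponent in Eq.(\ref{cue}) converges in law.

To prove uniform integrability, keep finitely many modes and let $V_-$ be the negative part of the truncated matrix. Then $\|V_-\|\le1-c_0$, and $\operatorname{tr}V_-$ is bounded independently of the truncation. Choose $s>1$ with $s(1-c_0)<1$. The vector $y=\re\,(iv(w,i\nu_I))$ does not depend on $w$. If $Y$ is an auxiliary standard Gaussian vector, the $s$th absolute moment of the exponential is at most
\[
\big\langle e^{sy\cdot X+sX\cdot V_-X/2}\big\rangle_n
=\mathbb E_Y\big\langle e^{(sy+\sqrt s\,V_-^{1/2}Y)\cdot X}\big\rangle_n
\le\mathbb E_Y\,e^{|sy+\sqrt s\,V_-^{1/2}Y|^2/2}.
\]
This is bounded uniformly in $n$, $w$ and the truncation, which Fatou's lemma then removes.

The average in Eq.(\ref{cue}) therefore tends to $\det(1+V)^{-1/2}e^{-v\cdot(1+V)^{-1}v/2}$, with $v=v(w,i\nu_I)$. The sum over $w$ is dominated by a multiple of $e^{-S_w}$. Together with Eq.(\ref{EG}), this proves Eq.(\ref{PG}).

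\medskip\noindent{\em The dielectric.} We next choose $\Gamma$ so that $\E^\Gamma$ is close to $\E_b$, using the coated discs of Hashin and Shtrikman \cite{hs}. Put $f=(1-b)/(1+b)$. By Vitali's covering theorem there are finitely many disjoint closed discs $\Delta_c$, with centres $c$ and radii $r_c\le r$, which avoid the $B_j$ and leave uncovered outside them an area at most $r$. In $\Delta_c$ we place the concentric circles of radii $\sqrt f\,r_c$ and $\frac12\sqrt f\,r_c$.

Take $\nu=\nu_I$, and let $\phi_*=u_w+4\pi bG\nu$ be the minimizer in Eq.(\ref{E}). It has bounded second derivatives outside the $B_j$. In $\Delta_c$ put $y=z-c$, $A=\nabla\phi_*(c)$ and
\[
U=\frac{A\cdot y}{1-f}\Big(1-\frac{fr_c^2}{|y|^2}\Big)\quad\hbox{for }|y|\ge\sqrt f\,r_c,
\]
with $U=0$ in the core $|y|\le\sqrt f\,r_c$. The function $U$ is harmonic in the shell. On $\partial\Delta_c$ it equals $A\cdot y$, and its normal derivative is $b^{-1}A\cdot y/r_c$. Hence
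\begin{equation}
\int_{\Delta_c}|\nabla U|^2=b^{-1}|A|^2|\Delta_c|. \label{HS}
\end{equation}

Define a trial function $\phi_1$ equal to $\phi_*$ outside the discs $\Delta_c$, and in $\Delta_c$ by
\[
\phi_1=\phi_*(c)+U+\omega\,\big(\phi_*-\phi_*(c)-A\cdot y\big).
\]
The cutoff $\omega$ is $0$ in the core and $1$ on $\partial\Delta_c$, with gradient $O(1/r_c)$. Thus $\nabla\phi_1=\nabla U+O(r)$ in $\Delta_c$. Since $\phi_1$ is constant on every circle, $\langle\mu,\phi_1\rangle=0$ for all admissible $\mu$, and so
\[
\E^\Gamma(w,\nu)\le{\cal A}\equiv\frac1{8\pi}\int|\nabla\phi_1|^2-\langle\nu,\phi_1\rangle .
\]

For the opposite bound consider the vector field
\[
j=b^{-1}\nabla\phi_*+\sum_c{\bf 1}_{\Delta_c}\big(\nabla U-b^{-1}A\big).
\]
The added terms have no normal component on $\partial\Delta_c$. Therefore $-\operatorname{div}j=4\pi(\nu+\mu)$, where $\mu$ is proportional to $A\cdot y$ on each outer circle and is admissible. Insert $|\nabla\phi|^2\ge2j\cdot\nabla\phi-|j|^2$ into the variational formula for $\E_1(w,\nu+\mu)$. The resulting expression is unchanged when a periodic function is added to $\phi$, so we may evaluate it at $\phi_1$. This gives
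\[
\E^\Gamma(w,\nu)\ge{\cal A}-\frac1{8\pi}\int|j-\nabla\phi_1|^2 .
\]

In the discs $\Delta_c$ we have $j-\nabla\phi_1=O(r)$, and Eq.(\ref{HS}) gives $\int|\nabla\phi_1|^2=b^{-1}\int|\nabla\phi_*|^2+O(r|\Delta_c|)$. The uncovered region contributes errors bounded by a multiple of the integral of $|\nabla\phi_*|^2$ over it. Inside $B_j$ this gradient is bounded independently of $\eta$, because a uniformly charged circle has a constant logarithmic potential in its interior. Altogether,
\begin{equation}
|\E^\Gamma(w,\nu_I)-\E_b(w,\nu_I)|\le(C_\eta r+C\eta^2)(1+|w|^2). \label{hom}
\end{equation}

Now let $\eta\to0$, choosing $r$ so that $C_\eta r\to0$. Both forms satisfy
\[
\E(w,i\nu)=\E(w,0)-\E(0,\nu)+i\,[\E(w,\nu)-\E(w,0)-\E(0,\nu)],
\]
so Eq.(\ref{hom}) controls them at $i\nu_I$ as well. The inequality $\E^\Gamma(w,0)\ge S_w$ dominates the sum over $w$. Comparing Eqs.(\ref{PE}) and (\ref{PG}), we find $P^\Gamma(\eta^{-b}t)\to\Theta_b(a)P_b(t)$. Hence $P_b\in{\cal H}$. By Eq.(\ref{loc}), the same holds with $K_\infty$ in place of $K_L$.

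The restriction $b\le1$ is needed for this statement. Four alternating charges on a very small square give, after rescaling, the polynomial $1+4t^2+4^bt^4$, whose zeros leave the imaginary axis when $b>1$. The same example appears for one-component gases in Ref.~\cite{four}, which traces it to Ref.~\cite{cosw}.

\medskip\noindent{\em The continuum.} Cover the torus, or a bounded part of the cylinder, by a rectangular grid of fixed shape with cells of area $\delta$. Put positive charges at the centres and negative charges at the corners. Let $t_j$ be the integral of $m_{q_j}$ over the cell-sized rectangle centred at $z_j$. Then $P_b(t)$ is the series (\ref{Z}) with $K$ replaced by a step function $K^\delta$, and $K^\delta\to K$ almost everywhere.

For nonnegative $t_j$, the polynomial $P_b(\zeta t)=\sum a_n\zeta^{2n}$ is even and has no zeros in $\re\zeta>0$. It therefore equals $\prod(1+r_k\zeta^2)$ with $r_k\ge0$, and
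\begin{equation}
a_n\le a_1^n/n!\ . \label{newton}
\end{equation}
The coefficient $a_1$ is a Riemann sum for an integral with the integrable singularity $|z|^{-2b}$, so it stays bounded. Hence $\int K^\delta\le C^nn!$ over a fixed bounded region.

Choose $b<b'<1$ and put $\kappa=b/b'$. The kernel at $b$ is at most a constant times the $\kappa$th power of the kernel at $b'$. Thus $K^\delta$ is bounded in $L^{1/\kappa}$, and converges in $L^1$. H\"older's inequality also gives $\int K\le C^nn!^\kappa$. It follows that the series (\ref{Z}) converges, that $P_b\to Z$ uniformly for bounded masses, and that Eq.(\ref{newton}) holds in the limit. Moreover, $Z(\zeta m_\pm)$ is entire in $\zeta^2$, of order at most $1/(2-\kappa)<1$.

Suppose now that $|\im m_\pm|\le C\re m_\pm$. Consider the masses $\zeta\re m_\pm+\zeta'\im m_\pm$ on the connected open set $\re\zeta>C|\re\zeta'|$. Each $t_j$ is either zero or has a positive real part, so $P_b\ne0$ there. The limit $Z$ is entire in $(\zeta,\zeta')$ and equals $1$ at the origin. By Hurwitz's theorem it does not vanish on this set, which contains $(1,i)$. Hadamard's factorization theorem then gives Eq.(\ref{A}), and (A) is proved.

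The exponential map changes $K_\infty$ into the planar Coulomb kernel times positive one-body weights. So (A) contradicts the statement of Ref.~\cite{nw} mentioned in the introduction. The criterion used there requires $\int:\!\cos\lambda\varphi\!:$ to have a tail heavier than a Gaussian one. In fact its tail is bounded by $\exp(-ct^{2/b})$ (Theorems 1.3 and 1.4 of Ref.~\cite{jsw}), which is lighter than Gaussian for all $b<1$.

\section{The thermodynamic limit and the sum of the series}

To take the volume to infinity, we must keep the zeros away from the origin and control the influence of distant regions. Both follow from an inequality which holds for any real, even polynomial in ${\cal H}$ that is affine in each variable.

\medskip\noindent{\em A resolvent inequality.} For real $x$, let $F(x)=P_b(ix)$ and $W=\ln|F|$, and denote derivatives of $W$ by subscripts. The polynomial $F$ is real, affine in each variable, and has no zeros with all variables in the upper half-plane. Such a polynomial satisfies $\partial_iF\,\partial_jF\ge F\,\partial_i\partial_jF$ at all real points \cite{branden}. Thus $W_{ij}\le0$ wherever $F\ne0$; on the diagonal, $W_{ii}=-W_i^2$. Put $Q_{ij}=(-W_{ij})^{1/2}$.

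Since $F$ is affine in $x_k$, we have $W(x+se_k)=W(x)+\ln|1+sW_k(x)|$. Differentiating twice,
\[
0\ge W_{ij}(x+se_k)=W_{ij}+s'W_{ijk}-s'^2W_{ik}W_{jk},\qquad s'=\frac s{1+sW_k}.
\]
The variable $s'$ takes all real values except at most one. The discriminant is therefore nonpositive, which means $|W_{ijk}|\le2Q_{ij}Q_{ik}Q_{jk}$. Wherever $Q_{ij}\neq0$, this reads
\begin{equation}
|\partial_kQ_{ij}|\le Q_{ik}Q_{kj}. \label{res}
\end{equation}
For a Hermitian determinant, $Q_{ij}$ is the modulus of an entry of the resolvent, and Eq.(\ref{res}) follows from the resolvent identity. We see that it survives the interaction.

Return to the grid. Let $d_{ij}$ be the spatial distance between $z_i$ and $z_j$, that is, the distance along the ring or the line. For $k=1,2$ define
\[
\|Q\|_k=\max_i\Big(\delta\sum_j\big(Q_{ij}e^{\epsilon d_{ij}}\big)^k\Big)^{1/k}.
\]
Minkowski's inequality gives $\|\delta\,QQ\|_k\le\|Q\|_1\|Q\|_k$. Follow a ray $x=sy$ with $|y_j|\le\delta$. Along it, each $Q_{ij}$ is continuous and either vanishes identically or has isolated zeros, so Eq.(\ref{res}) can be integrated. Gronwall's inequality yields
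\begin{equation}
\|Q(s)\|_k\le\frac{\|Q(0)\|_k}{1-s\|Q(0)\|_1}. \label{gron}
\end{equation}
As long as this bound is finite, $|W_i|=Q_{ii}$ is bounded, and $F$ cannot reach zero.

At $x=0$, $Q_{ij}$ equals $(K^{(2)})^{1/2}$ for opposite charges and $0$ otherwise. Fix $m_1<m_0$. By Eqs.(\ref{ints})--(\ref{dom}) and dominated convergence, we can choose $\epsilon>0$ and $L_0$ with the following property. On the cylinder and on all tori with $L\ge L_0$, sufficiently fine grids have $m_1\|Q(0)\|_1\le c<1$ and $\|Q(0)\|_2\le C$. Therefore
\begin{equation}
F(x)\ne0\quad\hbox{and}\quad\|Q(x)\|_2\le C'\qquad\hbox{whenever all }|x_j|\le m_1\delta. \label{cube}
\end{equation}

\medskip\noindent{\em The limit of infinite volume.} Let $\rho=(\rho_+,\rho_-)$ take values in $[0,1]$. Let $h=(h_+,h_-)$ be nonnegative and bounded, with bounded support. Define
\[
M(\zeta;\rho,h)=\frac d{ds}\ln Z(\zeta\rho+sh)\Big|_{s=0}.
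\]
On the grid, $M$ is an odd, real rational function of $\zeta$. It has $\re M\ge0$ for $\re\zeta>0$, because the zero of $P_b$ in any one variable lies in the closed left half-plane. Its poles are therefore simple and imaginary, with positive residues, and at infinity it grows at most linearly, with a nonnegative coefficient. By Eq.(\ref{cube}) the poles lie outside $|\zeta|\le m_1$. Hence
\begin{equation}
M=\zeta\int_{[0,m_1^{-2}]}\frac{d\xi(r)}{1+r\zeta^2},\qquad \xi\ge0,\qquad \int d\xi=M'(0)\le C\|h\|_{L^1}. \label{foster}
\end{equation}
This representation passes to the continuum by Hurwitz's theorem and weak compactness. It bounds $M$ locally uniformly off the rays $\pm i[m_1,\infty)$, independently of the volume.

Suppose that $\rho$ and $\rho'$ agree within spatial distance $d$ of the support of $h$. Interpolate linearly between them at an imaginary $\zeta$. The derivative of $M$ is a sum of terms $W_{ij}=-Q_{ij}^2$ with $d_{ij}\ge d$, up to the size of a cell. By Eq.(\ref{cube}), on the grid and hence in the continuum,
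\begin{equation}
|M(iy;\rho,h)-M(iy;\rho',h)|\le C\|h\|_{L^1}e^{-2\epsilon d},\qquad -m_1<y<m_1. \label{local}
\end{equation}

Fix $\rho$ on the cylinder, and let $\rho_\ell$ be its restriction to $|x_1|\le\ell/2$. Identify the ring with $|x_1|\le L/2$, and write $M_L$ and $M_\infty$ for the two models. On the segment $\zeta=iy$, Eq.(\ref{local}) shows that $M_\infty(\rho_\ell)$ converges as $\ell\to\infty$. It also shows that $M_L(\rho_L)-M_L(\rho_\ell)=O(e^{-\epsilon\ell})$, uniformly in $L\ge\max(\ell,L_0)$. At fixed $\ell$, Eqs.(\ref{loc}) and (\ref{newton}) give $M_L(\rho_\ell)\to M_\infty(\rho_\ell)$. Hence
\begin{equation}
\lim_{L\to\infty}M_L(\zeta;\rho_L,h)=\lim_{\ell\to\infty}M_\infty(\zeta;\rho_\ell,h) \label{same}
\end{equation}
on the segment. By Eq.(\ref{foster}) and Vitali's theorem, the convergence extends to the whole cut plane. Since $m_1<m_0$ was arbitrary, it holds off the rays $\pm i[m_0,\infty)$.

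For the pressure, take $\rho=1$ and let $h_\pm$ be the indicator function of a strip of unit spatial width. On the ring, translation invariance gives $d\ln Z_T/dm=LM_L$. On the cylinder, $d\ln Z_{SG}/dm$ is a sum of such terms over strips. Those far from the ends approach the limit (\ref{same}), by Eq.(\ref{local}) and Vitali's theorem, and the others are bounded by Eq.(\ref{foster}). The two pressures therefore exist and coincide, and
\begin{equation}
\frac{dp}{d(m^2)}=\int_{[0,m_0^{-2}]}\frac{d\xi(r)}{1+rm^2},\qquad \xi\ge0,\qquad\int d\xi=J(b), \label{stieltjes}
\end{equation}
where we have rescaled the limiting measure by $1/2\beta$.

An atom of $\xi$ at $r=0$ would make $p$ grow like $m^2$. To exclude it, recall that $K_\infty$ at $b$ is exactly the $\kappa$th power of $K_\infty$ at $b'=b/\kappa<1$. Write $m=s^{2-\kappa}$. Applying H\"older's inequality to Eq.(\ref{Z}), and then Eq.(\ref{newton}) at $b'$, we obtain
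\[
Z_{SG}(m)\le\big(e^{\beta\ell J(b')s^2}\big)^\kappa\Big(\sum_n\frac{(\beta\ell s^2)^{2n}}{n!^2}\Big)^{1-\kappa}\le e^{C\beta\ell s^2}.
\]
Thus $p(m)\le Cm^{2/(2-\kappa)}=o(m^2)$, and there is no atom.

Integrating Eq.(\ref{stieltjes}) now gives Eq.(\ref{B}), with $N$ the image of $d\xi/r$ under $t=r^{-1/2}$. The Taylor coefficients are
\begin{equation}
c_k=\frac{(-1)^{k-1}}k\int t^{-2k}dN(t). \label{ck}
\end{equation}
The convergence in Eq.(\ref{B}) is uniform near $m=0$, so these are the limits of the coefficients of $\ln Z$ per unit volume. They alternate in sign, and the radius of convergence is $m_*=\min\operatorname{supp}N$. This is finite because $N\ne0$, and it is proportional to $T^{2-b}$ by scaling.

For the correlation functions, let $m>0$ and $\zeta=m+\|h\|_\infty$. Then
\[
\ln\frac{Z(m+h)}{Z(m)}=\int_0^1M\Big(\zeta;\frac{m+sh}\zeta,h\Big)ds,
\]
where on the cylinder $m$ is understood to be cut off at $|x_1|=\ell/2$. By Eqs.(\ref{foster}) and (\ref{same}), this has the same limit in the two models. Since $K\ge0$, we also have $|Z(m+\sum s_ih_i)|\le Z(m+\sum|s_i|h_i)$ for complex $s_i$ and nonnegative $h_i$. The ratios $Z(m+\sum s_ih_i)/Z(m)$ are thus locally bounded, and they converge for $s_i\ge0$. By Vitali's theorem their derivatives at $s=0$ converge as well. These derivatives are the smeared correlation functions, so (B) is proved.

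\medskip\noindent{\em Summation.} What remains is the classical theory of Stieltjes series \cite{bgm}. By Eq.(\ref{ck}), the coefficients $c_1,\dots,c_{2n}$ give the first $2n$ moments of $\xi$. They therefore determine its $n$-point Gauss quadrature $\xi_n$. (If $\xi$ has fewer than $n$ points in its support, take $\xi_n=\xi$.) With $s=m^2$, the Pad\'e approximant is $\int d\xi_n/(1+rs)$.

Let $Y$ be a real polynomial of degree at most $n$ with $Y(-1/s)=1$. Then $(1-Y^2)/(1+rs)$ is a polynomial in $r$ of degree less than $2n$, which $\xi_n$ integrates exactly. Hence
\[
\frac{d(p-p_n)}{ds}=\int\frac{Y(r)^2}{1+rs}\,(d\xi-d\xi_n).
\]
Choosing $Y$ to vanish at the nodes of $\xi_n$ shows that this is nonnegative. Choosing instead the Chebyshev polynomial $Y=T_n(1-2m_0^2r)/T_n(1+2m_0^2/s)$ shows that
\[
\frac{d(p-p_n)}{ds}\le\frac{dp/ds}{T_n(1+2m_0^2/s)^2}\le4\left(\frac{\sqrt{s+m_0^2}-m_0}{\sqrt{s+m_0^2}+m_0}\right)^{2n}\frac{dp}{ds}.
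\]
The ratio in parentheses increases with $s$, so integrating over $s$ gives Eq.(\ref{C}).

\medskip
To conclude, for every attractive coupling the thermal mass expansion common to the massive Thirring and sine-Gordon models determines their pressure at all masses, although it converges only for $m\lesssim T^{2-b}$. The pressure has the form it would have for free fermions whose Dirac eigenvalues had the density $dN$, and finitely many orders of the expansion bound it from both sides. We have not treated repulsive couplings, real chemical potentials or correlations of the field $\psi$ itself, and the exact value of $m_*$ remains to be found.

\end{document}
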